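# Demazure operators and the distribution of the half-space Airy sheet

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real boundary parameter, we determine the joint law of the half-space Airy sheet at arbitrarily many starting points and end points by an absolutely convergent series of explicit contour integrals. The series is the limit of an exact formula for the colored half-space TASEP. In that formula, the role of Grothendieck polynomials is played by generating functions of symmetric growth diagrams, which are governed by Demazure operators of type BC.

## 1. Introduction

The totally asymmetric simple exclusion process (TASEP) moves particles in one direction along a lattice, with at most one on each site. It is the basic solvable model in the KPZ universality class, and its solutions are closely tied to K-theoretic Schubert calculus. Motegi and Sakai [MS13] identified its wave functions with Grothendieck polynomials. Iwao, Motegi and Scrimshaw [IMS23] proved that the kernels of the four processes of Dieker and Warren [DW08] are refined (dual) Grothendieck functions, and deduced multi-point formulas.

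These results concern one species of particle and the Grassmannian. Flag varieties correspond to the colored TASEP, a random walk on a 0-Hecke monoid [Buf20, MPPY24] that runs all initial conditions with the same clocks. Its scaling limit is the directed landscape [DOV22, ACH24], whose fixed-time marginal is the Airy sheet. The formulas for a single TASEP do not give the joint law of the sheet at several starting points and several end points; see [MQR21, Sec. 4].

On a half-line with a reservoir, the Weyl group has type BC, and the limit is the half-space directed landscape $\mathcal L^\rho$ of Dauvergne and Zhang [DZ26]. We compute the law of the *half-space Airy sheet* $\mathcal L^\rho(x,0;y,1)$.

A *height array* on $\mathbb Z^2$, or on a box $[-p,p]\times[-q,q]$, is a function $g$ such that

- $g(0,0)\in\mathbb Z$ and $g(-x,-y)=g(x,y)$;
- values at neighboring points differ by $\pm\frac12$;
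- $g(x,y)-g(x-1,y)$ is weakly increasing in $y$.

For $y\ge0$, the move $\sigma_y$ replaces $g(x,y')$ by $\max\{g(x,y'-1),g(x,y'+1)\}-\frac12$ for all $x$ and $y'=\pm y$. The *colored half-space TASEP* $\mathsf h_t$ starts from $\mathsf h_0(x,y)=-|x-y|/2$ and applies $\sigma_y$ at rate $r_y$, where $r_0=\gamma$ and $r_y=1$ for $y\geq1$.

Fix $\rho\in\mathbb R$ and points $0=x_0<\dots<x_k$ and $0=y_0<\dots<y_l$, with $k,l\ge1$. For a large integer $M$, put $\gamma=\frac12-\frac{\rho}{4M}$, $X_{\pm i}=\pm\lfloor 8M^2x_i\rfloor$, $Y_{\pm j}=\pm\lfloor 8M^2y_j\rfloor$, and
$$\mathcal H^M_{ij}=M^{-1}\mathsf h_{16M^3}(X_i,Y_j)+4M^2\qquad(|i|\le k,\ |j|\le l).\tag{1.1}$$
This array lies in the cone $\mathcal C$ of real arrays $h_{ij}=h_{-i,-j}$ for which every $D_a(j)=h_{a,j}-h_{a-1,j}$ is weakly increasing in $j$. For $h\in\mathcal C$, set
$$s_{aj}=D_a(j)-D_a(-j),\qquad s'_{aj}=D_a(j-1)-D_a(-j).\tag{1.2}$$

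Let $n$ be even. The letters $U,V,W,Z$ denote $n$-tuples of variables, and $\Sigma Z^r=\sum_i z_i^r$. Define
$$E(Z;Z')=\prod_{i,j}(z'_j-z_i),\quad L(Z)=\prod_{i<j}\frac1{z_i+z_j}\prod_i\frac1{z_i+\rho},\quad dZ=\frac1{n!}\prod_{i\ne j}(z_i-z_j)\prod_i\frac{dz_i}{2\pi\mathbf i}.$$
The operation $\operatorname{Res}_{Z\subset A}$ multiplies by $\prod_{i\ne j}(z_i-z_j)$ and sums, over the subsets $\{a_1,\dots,a_n\}$ of $A$, the residue at $z_1=a_1,\dots,z_n=a_n$.

Given tuples $U_0,\dots,U_l$, define operators on entire functions of $k$ tuples by
$$(T_j\phi)(Z_1,\dots,Z_k)=\operatorname{Res}\Bigg[\frac{L(Z'_1)}{L(W_1)}\prod_{a=1}^k\frac{E(W_{a+1};Z_a)E(W_{a+1};Z'_a)\,e^{s'_{aj}\Sigma Z'_a-s_{aj}\Sigma W_a}}{E(W_{a+1};W_a)E(W_a;Z_a)E(W_a;Z'_a)E(Z'_{a+1};Z'_a)}\,\phi(Z'_1,\dots,Z'_k)\Bigg].\tag{1.3}$$
Here $W_{k+1}=U_j$ and $Z'_{k+1}=U_{j-1}$. One first applies $\operatorname{Res}_{Z'_a\subset W_a\cup U_{j-1}}$ for $a=k,\dots,1$, and then $\operatorname{Res}_{W_a\subset Z_a\cup(-U_{j-1})}$ for $a=1,\dots,k$. We will see that all these poles are simple and that the resulting finite sum is entire in $Z_1,\dots,Z_k$.

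Finally, with $Z_{k+1}=U_l=V$, let
$$\begin{aligned}\psi_h(V)={}&\frac{e^{-h_{k,-l}\Sigma V-(x_k+y_l)\Sigma V^2}}{L(V)}\int L(Z_1)\,(T_l\cdots T_11)\prod_{a=1}^k\frac{e^{(x_a-x_{a-1})\Sigma Z_a^2+D_a(l)\Sigma Z_a}}{E(Z_{a+1};Z_a)}\,dZ_a\\&\times\prod_{j=1}^l\frac{e^{(y_j-y_{j-1})\Sigma U_{j-1}^2+(h_{k,-j}-h_{k,1-j})\Sigma U_{j-1}}}{E(U_j;U_{j-1})}\,dU_{j-1}.\end{aligned}\tag{1.4}$$
The contours are upward vertical lines with
$$\operatorname{Re}V<\operatorname{Re}U_{l-1}<\dots<\operatorname{Re}U_0<\operatorname{Re}Z_k<\dots<\operatorname{Re}Z_1<-|\rho|.$$
For $n=0$ we set $\psi_h=1$.

**Theorem 1.1.** *The arrays $\mathcal H^M$ converge in law to a random array $\mathcal H\in\mathcal C$, and $(\mathcal H_{ij})_{i,j\ge0}$ has the law of $(\mathcal L^\rho(x_i,0;y_j,1))_{i,j}$. For every $h\in\mathcal C$, the function $\psi_h$ extends to an entire function, and*
$$\mathsf P(\mathcal H\le h)=\sum_{n=0}^\infty\frac1{n!}\int_{(\delta+\mathbf i\mathbb R)^n}\psi_h(\overline V)\,e^{\Sigma\overline V^3/3}\prod_{i<j}\Big(\frac{v_i-v_j}{v_i+v_j}\Big)^2\prod_{i=1}^n\Big(\frac{\rho-v_i}{\rho+v_i}\Big)^{(-1)^n}\frac{dv_i}{4\pi\mathbf i\,v_i}.\tag{1.5}$$
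*Here $\delta\ge2|\rho|+x_k+y_l+3$, and $\overline V$ is $(v_1,\dots,v_n)$ for even $n$ and $(v_1,\dots,v_n,-\rho)$ for odd $n$. The $n$-th integral converges absolutely and is $O(e^{-cn^{5/3}})$ for some $c>0$. Formula (1.5) determines the law of $\mathcal H$, and hence all finite-dimensional distributions of the half-space Airy sheet.*

The entries with $ij<0$ come from paths forced to touch the boundary [DZ26, Rem. 1.4]. The series is asserted only for $h$ in the cone $\mathcal C$ that carries the law. Other probabilities are recovered from it by the successive inversion in Lemma 6.4.

Theorem 1.1 comes from an exact formula at finite time. In Section 3 we attach a symmetric rational function $\Psi_g$ to each height array $g$ on a box, and in Section 5 we compute it.

**Theorem 1.2.** *Let $\gamma=1/(1+\alpha)$ with $\alpha>0$, and put $\varepsilon(V)=\frac12\sum_i\frac{v_i-1}{v_i+1}$. For every height array $g$ on a box,*
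$$\mathsf P(\mathsf h_t\le g)=\sum_{n\ge0}\frac1{n!}\oint\Psi_g(\overline V)\,e^{t\varepsilon(\overline V)}\prod_{i<j}\Big(\frac{v_i-v_j}{1-v_iv_j}\Big)^2\prod_{i=1}^n\Big(\frac{1-\alpha v_i}{v_i-\alpha}\Big)^{(-1)^n}\frac{dv_i}{2\pi\mathbf i(1-v_i^2)}.\tag{1.6}$$
*The sum is finite, the contours are small circles around $0$, and $\overline V$ is $V$ for even $n$ and $(V,\alpha)$ for odd $n$.*

We now compare with earlier work. For a single starting point on the boundary, Pfaffian formulas go back to [BR01, SI04, BBCS18]. Zhang [Zha24] solved the half-space TASEP from one general initial condition; see also [dGMRW25, CZ26]. In the limit this gives events $\{\mathcal L^\rho(x,0;y,1)\le a(x)+b(y)\text{ for all }x,y\}$. These correspond to the smallest face of $\mathcal C$, on which our integrand factors (Example 5.4). Building on [DS26], Syed [Sye26] expressed the sheet at $\rho=0$ through an extended full-space sheet. We know of no earlier formula for the joint law of the half-space sheet at several starting points and several end points.

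The proof follows the principle of [IMS23] that local particle moves should be operators on a generating function of tableaux. Our tableaux are growth diagrams with van Leeuwen's local rule [vL98], and the operators arise from a string property like that of Demazure crystals [Kas93]. We compose them in the pattern of a double-row transfer matrix [Skl88]. Estimating (1.4) directly gives only $e^{O(n^2\log n)}$, which is too weak for convergence. Interpolating this with the positivity of the tableau sum improves it to $e^{O(n^{3/2}\log n)}$, which suffices.

Section 2 collects background. Section 3 constructs $\Psi_g$, and Section 4 proves Theorem 1.2. Section 5 gives the integral formula, Section 6 proves Theorem 1.1, and Section 7 contains concluding remarks.

## 2. Background

In Sections 2–5 the variables are multiplicative, and $n$ is even unless stated otherwise.

### 2.1. Symmetric functions

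A *signature* is a weakly decreasing element $\lambda$ of $\mathbb Z^n$ or $(\mathbb Z+\frac12)^n$. Write $|\lambda|=\sum\lambda_i$ and $\tau(\lambda)=\alpha^{\lambda_1-\lambda_2+\dots-\lambda_n}$, and let $s_\lambda$ be the Schur function. A *step* $\lambda\to\mu$ is a pair of signatures with $\mu-\lambda\in\{\pm\frac12\}^n$.

Put $Z^s=\prod z_i^s$ for an exponent $s$, $c(z)=\frac12(z^{1/2}+z^{-1/2})$, and $c(Z)=\prod c(z_i)$. Define
$$\mathsf E(Z;Z')=\prod_{i,j}\Big(1-\frac{z'_j}{z_i}\Big),\quad\mathsf L(Z)=\prod_{i<j}\frac{z_iz_j}{z_iz_j-1}\prod_i\frac{z_i}{z_i-\alpha},\quad\mathsf S(Z)=\prod_{i<j}\frac{z_i-z_j}{1-z_iz_j}.$$
Let $\mathsf dZ=\frac1{n!}\prod_{i\ne j}(1-z_i/z_j)\prod\frac{dz_i}{2\pi\mathbf iz_i}$. The Pieri, Littlewood and Cauchy identities [Mac95, Ch. I] read
$$c(bZ)s_\lambda(Z)=2^{-n}\sum_{\mu:\,\lambda\to\mu}b^{|\mu|-|\lambda|}s_\mu(Z),\tag{2.1}$$
$$\sum_{\lambda_1\le H}\tau(\lambda)s_\lambda(Z)=Z^H\mathsf L(Z),\qquad\sum_{\lambda_1\le H}s_\lambda(Z)s_\lambda(1/Z')=\frac{Z^HZ'^{-H}}{\mathsf E(Z;Z')}.\tag{2.2}$$
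The sums in (2.2) run over $\lambda\in(H+\mathbb Z)^n$. They converge for $|z_i|>\max(1,\alpha)$ and for $|z_i|>|z'_j|$, respectively. By orthogonality, integration against the Cauchy kernel deletes all $s_\lambda$ with $\lambda_1>H$.

Antisymmetric functions form an algebra under the signed shuffle product $\wedge$, in which $e^\omega=\operatorname{Pf}[\omega(v_i,v_j)]$. We use two standard Pfaffians [Ste90], where $\ell_i=\lambda_i-i+1$:
$$\mathsf S(Z)=\operatorname{Pf}\Big[\frac{z_i-z_j}{1-z_iz_j}\Big],\qquad\tau(\lambda)=\operatorname{Pf}\big[\alpha^{\ell_i-\ell_j-1}\big]_{i<j}.\tag{2.3}$$

### 2.2. Growth diagrams

Consider two steps $\mu\to\lambda\to\nu$. Call row $i$ *free* if $\mu_i=\nu_i$, and give it the sign of $\lambda_i-\mu_i$. In the other rows $\lambda_i$ is forced. The map $\lambda\mapsto\operatorname{sort}(\mu+\nu-\lambda)$ replaces $+^a-^b$ by $+^b-^a$ in each block of free rows with equal $\mu_i$. After shifting the steps to $\{0,1\}^n$ and transposing, it is the Bender–Knuth involution.

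A *growth diagram* on a box is a family of signatures $\lambda(x,y)$, with neighbors joined by steps, such that
$$\lambda(x+1,y+1)=\operatorname{sort}\big(\lambda(x+1,y)+\lambda(x,y+1)-\lambda(x,y)\big).\tag{2.4}$$
It is determined by arbitrary steps along any monotone lattice path from $(-p,q)$ to $(p,-q)$.

The diagram is *symmetric* if $\lambda(0,0)\in\mathbb Z^n$ and $\lambda(-x,-y)=\lambda(x,y)$. Symmetric diagrams correspond bijectively to sequences of $m=p+q$ steps along any monotone *half path* from $(0,0)$ to $(p,-q)$. By (2.4), their first row $\lambda_1(x,y)$ is a height array, and $|\lambda(x,y)|-|\lambda(x,y-1)|$ does not depend on $x$.

For $\mu\to\lambda\to\nu$, read the signs of the free rows in order of increasing $i$, and repeatedly cancel adjacent pairs $-+$. The *lowering operator* changes the last uncancelled $+$ to $-$. Its orbits are called *strings*.

Moving one strip through a skew tableau by Bender–Knuth involutions performs jeu de taquin slides [BSS96], and slides commute with lowering operators [vL01]. Applied to consecutive columns of a growth diagram, these two facts give the following.

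**Proposition 2.1.** *Fix $y$ with $|y|<q$. In a growth diagram, the triples $\lambda(x,y+1)\to\lambda(x,y)\to\lambda(x,y-1)$ occupy the same position in strings of the same length, for all $x$. Lowering all of them gives a growth diagram.*

### 2.3. The particle process

Let $g^{(y)}$ be obtained from $g$ by replacing $g(x,y')$ with $\min\{g(x,y'-1),g(x,y'+1)\}+\frac12$ for all $x$ and $y'=\pm y$. Both $\sigma_y$ and $g\mapsto g^{(y)}$ sort two consecutive increments, so they preserve height arrays.

For height arrays $\eta$ and $g$, both $\sigma_y\eta\le g$ and $\eta\le g^{(y)}$ say that $\eta\le g$ away from the rows $\pm y$. A box can be enlarged without changing the event $\{\eta\le g\}$, by extending $g$ with outward increments $+\frac12$. Hence $F_t(g)=\mathsf P(\mathsf h_t\le g)$ satisfies
$$\partial_tF_t=\mathcal AF_t,\qquad(\mathcal AF)(g)=\sum_{y\ge0}r_y\big(F(g^{(y)})-F(g)\big),\tag{2.5}$$
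where the sum is finite.

Every height array satisfies $g(x,-y)\le g(x,y)$ for $x,y\ge0$. So for $x\ge0$, the function $-2\mathsf h_t(x,\cdot)$ on $\mathbb Z_{\ge0}$ is the height function of the half-space TASEP started from $|x-\cdot|$. This is the Poisson-avoiding metric of [DZ26]. Their Theorem 1.3, with $\epsilon=(2M)^{-2}$, gives the following.

**Theorem 2.2 ([DZ26]).** *With $\gamma=\frac12-\frac\rho{4M}$, the function $M^{-1}\mathsf h_{16M^3}(\lfloor8M^2x\rfloor,\lfloor8M^2y\rfloor)+4M^2$ converges in law to $\mathcal L^\rho(x,0;y,1)$, uniformly on compact sets of $x,y\ge0$.*

## 3. Demazure operators for growth diagrams

Let $g$ be a height array on a box. We also allow $g$ to be specified only on the columns $x=\pm X_i$, where $0=X_0<\dots<X_k=p$. Summing over symmetric growth diagrams, define
$$\Phi_g(V;b)=2^{-nm}\sum_{\lambda_1\le g}\tau(\lambda(0,0))\,s_{\lambda(p,-q)}(V)\prod_{y=1}^qb_y^{|\lambda(0,y)|-|\lambda(0,y-1)|},\qquad\Psi_g(V)=\frac{\Phi_g(V;1)}{\mathsf L(V)c(V)^m}.$$
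The sum converges for $|v_i|>\max(1,\alpha)$, and $\Psi_g=1$ for $n=0$. By (2.1), enlarging the box as in Section 2.3 does not change $\Psi_g$. Exchanging $x$ and $y$ does not change it either, and $\Psi_{g+N}=V^N\Psi_g$ for $N\in\mathbb Z$.

### 3.1. The exchange relation

Define
$$\pi_y\phi=\frac{b_{y+1}\phi-b_y\,\phi|_{b_y\leftrightarrow b_{y+1}}}{b_{y+1}-b_y}\quad(y\ge1),\qquad\pi_0\phi=\frac{(b_1+\alpha)\phi-(b_1^{-1}+\alpha)\,\phi|_{b_1\to1/b_1}}{b_1-b_1^{-1}}.$$
For $\alpha=0$ and $\alpha=1$ these are the Demazure operators of types C and B.

**Theorem 3.1.** *For $0\le y<q$ we have $\pi_y\Phi_g=\Phi_{g^{(y)}}$.*

*Proof.* By Proposition 2.1, applied at the rows $\pm y$, symmetric diagrams fall into strings. The diagrams counted by $\Phi_{g^{(y)}}$ form a union of strings.

Fix such a string and a column $x$. If row 1 of the signature is free and uncancelled, it is the last row to be lowered. Otherwise it never changes. Thus $\lambda_1(x,y)$ is constant along the string, except possibly at the bottom. At the bottom, row 1 is forced or has sign $-$, so
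$$\lambda_1(x,y)=\max\{\lambda_1(x,y-1),\lambda_1(x,y+1)\}-\tfrac12\le g(x,y).$$
Hence the condition $\lambda_1\le g$ selects either the whole string or only its bottom. It remains to check that $\pi_y$ sends the weight of the bottom to the weight of the string, and fixes the latter.

For $y\ge1$, up to a factor free of $b_y$ and $b_{y+1}$, these weights are $b_y^jb_{y+1}^{j+d}$ and $\sum_{i=0}^db_y^{j+i}b_{y+1}^{j+d-i}$. The claim follows.

For $y=0$, look at the column $x=0$, where all $n$ rows are free. The number of uncancelled rows is even, say $2d$, and the index of the $r$-th one has the parity of $r$. Going up from the bottom therefore multiplies $\tau$ alternately by $\alpha$ and $\alpha^{-1}$. The two weights are proportional to
$$b_1^d\qquad\text{and}\qquad b_1^d+\alpha b_1^{d-1}+b_1^{d-2}+\dots+b_1^{-d}.$$
The second equals $\pi_0b_1^d$ and is invariant under $b_1\to1/b_1$. ∎

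**Corollary 3.2.** *As a function of $g$, $\Psi_g(V)$ satisfies $\mathcal A\Psi=\mathcal A'\Psi=\varepsilon(V)\Psi$, where $\mathcal A'$ is $\mathcal A$ with $x$ and $y$ exchanged.*

*Proof.* At $b=1$, the operator $\pi_y-1$ becomes $\partial_{b_{y+1}}-\partial_{b_y}$, and $\pi_0-1$ becomes $(1+\alpha)\partial_{b_1}$. Since $r_0=1/(1+\alpha)$, the sum in (2.5) telescopes to $\partial_{b_q}\Phi_g$. After enlarging the box, $\Phi_g$ depends on $b_q$ only through a factor $c(b_qV)$, whose logarithmic derivative at $b_q=1$ is $\varepsilon(V)$. The claim for $\mathcal A'$ follows by symmetry. ∎

### 3.2. Types and chains

For $1\le y\le q$, the increment $g(X_i,y)-g(X_i,y-1)$ is weakly increasing in $i$. For $1\le a\le k+1$, say that step $y$ has *type* $a$ if the increment is $+\frac12$ exactly for $i>-a$, and *type* $-a$ if it is $+\frac12$ exactly for $i\ge a$.

Passing to $g^{(y)}$ with $y\geq1$ puts the types of steps $y$ and $y+1$ in weakly decreasing order. Passing to $g^{(0)}$ makes the type of step 1 negative.

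Call $g$ a *chain* if its types are positive and weakly increasing. If $s_a$ steps have type $a$, then $g(X_i,\cdot)$, for $i\ge0$, decreases up to $y=-(s_1+\dots+s_i)$ and increases afterwards. So only the constraints at the points
$$\big(X_i,\,-(s_1+\dots+s_i)\big),\qquad0\le i\le k,\tag{3.1}$$
matter. These points lie on a half path.

If $g$ is not a chain, some $y<q$ satisfies $\sigma_yg\ne g$ and $(\sigma_yg)^{(y)}=g$. Iterating, every $\Phi_g$ is obtained by Demazure operators from $\Phi_{g^0}$, where $g^0$ is a chain that agrees with $g$ on the rows $\pm q$.

### 3.3. Rationality

Put $\Gamma(v)=c(v)^p\prod_yc(b_yv)$ and $\Theta_g=\Phi_g\prod_{i<j}(v_j^{-1}-v_i^{-1})/\prod_i\Gamma(v_i)$. At $b=1$,
$$\Theta_g=(-1)^{\binom n2}\,\mathsf S(V)\Psi_g(V)\prod_i\frac{v_i}{v_i-\alpha}.\tag{3.2}$$

**Lemma 3.3.** *Fix $N$ and an integer $K\le\min g-4pq-m-N$. In all degrees $n\le N$,*
$$\Theta_g=(u_0+u_1\wedge\eta)\wedge e^\omega,\qquad\eta=\sum_{\ell<K}\alpha^{K-1-\ell}v^\ell,\qquad\omega=\sum_{\ell'<\ell<K}\alpha^{\ell-\ell'-1}v^\ell\wedge v^{\ell'}.$$
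*Here $u_0,u_1$ are finite linear combinations of wedge products of the functions $v^\ell/\Gamma(v)$ with $\ell\ge K-m/2$. Imposing also $\lambda_n(0,0)-n+1\ge A$, where $A\le K$, only restricts the sums in $\eta$ and $\omega$ to indices at least $A$.*

*Proof.* In (2.4), the parts of the output exceeding $H+1$ are determined by the parts of the three inputs exceeding $H$, in a way that does not depend on $n$. So the event $\lambda_1\le g$ depends only on the parts exceeding $\min g-4pq$ along a half path.

Along the half path, the numbers $\lambda_i-i+1$ form $n$ nonintersecting walks. The indicator of the event is a function $G$ of the set of space-time sites above the level $\min g-4pq-N$ that they visit. Extend $G$ by zero to all other sets of sites. It is unchanged when two walks exchange tails, so the usual sign-reversing involution lets us include intersecting families in the sum for $\Theta_g$.

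Walks starting below $K$ do not affect $G$. Summing such a walk from $\ell$ and dividing by $\Gamma$ gives $v^\ell$. The other walks start in the finite interval $[K,g(0,0)]$. Now expand the Pfaffian for $\tau$ in (2.3). Pairs of low walks give $e^\omega$. A low walk paired with a high one gives a multiple of $\eta$, and $\eta\wedge\eta=0$. ∎

The geometric series sum to
$$\eta=\frac{v^K}{v-\alpha},\qquad\omega=\frac{(vv')^K(v-v')}{(vv'-1)(v-\alpha)(v'-\alpha)}.\tag{3.3}$$

**Corollary 3.4.** *The function $\Psi_g\prod(1+v_i)^m$ is a symmetric Laurent polynomial with coefficients polynomial in $\alpha$. Its order at $v_i=0$ is at least $g(0,0)-C(m+1)$, where $C$ is an absolute constant.*

*Proof.* By (3.3), $\Theta_g\prod_{i<j}(1-v_iv_j)\prod_i(v_i-\alpha)(1+v_i)^m$ is an antisymmetric Laurent polynomial at $b=1$. Dividing by the Vandermonde determinant and using (3.2) proves the first claim.

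For a chain $g^0$, the constraints (3.1) apply to each walk separately. So $\Theta_{g^0}$ is the Pfaffian of its two-variable component, and Lemma 3.3 holds without the term $4pq$. Taking $N=2$ gives the bound on the order for $g^0$, for all $n$ and $b$. Demazure operators act only on $b$, so they preserve the resulting bound for $\Phi_{g^0}$. ∎

## 4. The colored process

Assume for now that $0<\alpha<1$. With all contours on a circle $|v|=r$, where $\alpha<r<1$, put
$$\Xi(g;f)=\sum_{n\text{ even}}\frac1{n!}\oint\mathsf S(V)^2\,\Psi_g(V)\prod_i\frac{(1-\alpha v_i)f(v_i)}{(v_i-\alpha)(1-v_i^2)}\frac{dv_i}{2\pi\mathbf i}.\tag{4.1}$$
If $f$ is meromorphic in the unit disc, the sum is finite. Indeed, the Vandermonde factor kills the residues once $n$ exceeds the total order of the poles in one variable, and this order is bounded by Corollary 3.4.

We first evaluate (4.1) for a Pfaffian Schur process [BR05]. Let $\mathsf P_\xi$ be the measure on sequences of partitions $\kappa^0\subseteq\dots\subseteq\kappa^m$, differing by vertical strips, with weight proportional to $\tau(\kappa^0)s_{\kappa^m}(\xi)$. Pad the partitions with zeros and place $\kappa^j-j/2$ along a half path. This gives a symmetric growth diagram. By the proof of Lemma 3.3, values of $\lambda_1$ above $4pq$ do not depend on the padding.

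**Proposition 4.1.** *Let $f_\xi(v)=\prod_j\frac{1-\xi_jv}{1-\xi_j/v}$. If $\min g$ is large enough in terms of the box, then $\mathsf P_\xi(\lambda_1\le g)=\Xi(g;f_\xi)$ as symmetric power series in $\xi$.*

*Proof.* For large $g$, every $\Psi_g$ is regular at $0$. So the $n$-th term of (4.1) has degree at least $n-1$ in $\xi$, and it vanishes if $\xi$ has fewer than $n-1$ variables. It therefore suffices to treat distinct $\xi_1,\dots,\xi_N\in(0,r)$ with $N$ even.

Apply Lemma 3.3 with $b=1$ and $A=1-N$, and call the restricted sum $\Theta^+$. The required probability is $\Theta^+(\xi)/e^{\omega^+}(\xi)$, where
$$\omega^+=\sum_{\ell>\ell'\ge A}\alpha^{\ell-\ell'-1}v^\ell\wedge v^{\ell'}=\frac{(vv')^A(v-v')}{(1-vv')(1-\alpha v)(1-\alpha v')}.$$
Put $\chi=v^A/(v-\alpha)$. Summing geometric series, the restricted versions of $\eta$ and $\omega$ are
$$\eta-\alpha^{K-A}\chi\qquad\text{and}\qquad\omega+\omega^++\frac{\alpha^{K-A}v^K}{1-\alpha v}\wedge\chi.$$
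Thus $\Theta^+=\widetilde\Theta\wedge e^{\omega^+}$ with $\widetilde\Theta=\Theta_g+\chi\wedge\Theta'$. In the unit polydisc, $V^{N-1}\Theta'$ has at most simple poles at $v_i=\alpha$. The function $V^{N-1}\widetilde\Theta$ is holomorphic there, since $\widetilde\Theta=\Theta^+\wedge e^{-\omega^+}$.

By (2.3), $e^{\omega^+}=\mathsf S(V)\prod v_i^A/(1-\alpha v_i)$. Expand the shuffle product over subsets of $\xi$, and write each summand as a residue. This gives
$$\mathsf P_\xi(\lambda_1\le g)=\sum_{\substack{n\le N\\ n\text{ even}}}\frac{(-1)^{\binom n2}}{n!}\oint\mathsf S(V)\widetilde\Theta(V)\prod_i\frac{(1-\alpha v_i)f_\xi(v_i)}{1-v_i^2}\frac{dv_i}{2\pi\mathbf iv_i}.$$
By (3.2), the part $\Theta_g$ contributes $\Xi(g;f_\xi)$.

It remains to show that $\chi(v_1)\Theta'(v_2,\dots,v_n)$ contributes zero. As a function of $v_1$, the integrand is proportional to
$$\frac1{1-v_1^2}\prod_{z\in\xi\cup\{\alpha\}}\frac{1-v_1z}{v_1-z}\prod_{j>1}\frac{v_1-v_j}{1-v_1v_j}.$$
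Move the contour to infinity. The residues at $\pm1$ cancel because $N+n$ is even. The residue at $v_1=1/v_j$ cancels the poles of $v_j$ at the points of $\xi$ and at $\alpha$, so the $v_j$-integral vanishes. ∎

**Lemma 4.2.** *For every height array $g$ on a box, $\Xi(g;1)=\mathbf 1\{\mathsf h_0\le g\}$.*

*Proof.* Take $g$ on a square $[-q,q]^2$. For $0\le i<q$, let $g_i$ be the restriction of $\sigma_i\sigma_{i+1}\mathsf h_0$ to this square. Let $\mathcal F$ be the finite family consisting of $g$, the $g_i$, and the arrays that occur when $\mathcal A$ or $\mathcal A'$ is evaluated at a $g_i$. We regard all of them on the box with $q+2$ in place of $q$.

Apply Proposition 4.1 to $g'+N$, for $g'\in\mathcal F$ and $N$ large, and specialize $s_\kappa\mapsto s_{\kappa'}(\zeta,\dots,\zeta)$ with $N$ copies of $\zeta\in(0,1)$. This gives a probability measure, and
$$v^Nf_\xi(v)=\Big(\frac{v+\zeta}{1+\zeta v}\Big)^N\longrightarrow1\qquad(\zeta\to1).$$

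Under this measure $\kappa^m_1\le N$. The steps of $\lambda_1$ have size $\frac12$, so the bounds at the two ends of the full path imply $\lambda_1-N\le\mathsf h_0$. Adding two boxes to each of the $N$ columns of $\kappa^0$ multiplies its marginal weight by $\zeta^{2N}$. Hence $\mathsf P(\kappa^0_1=N)\ge\zeta^{2N}$. Letting $\zeta\to1$ along a subsequence, we obtain a random height array $\beta$ with
$$\beta\le\mathsf h_0,\qquad\beta(0,0)=0,\qquad\Xi(g';1)=\mathsf P(\beta\le g')\quad(g'\in\mathcal F).$$

Suppose that $\beta(i,i)=0$ almost surely. We have $g_i(i,i)=-1$ and $g_i(i+1,i)=-\frac32$. So every array occurring in $\mathcal A'$ at $g_i$ is negative at $(i,i)$, and $\mathcal A'\Xi(g_i;1)=0$. By Corollary 3.2, $\mathcal A\Xi(g_i;1)=0$ as well. The terms of the latter sum are nonnegative, so $\mathsf P(\beta\le g_i^{(i)})=0$.

If $\beta(i+1,i+1)<0$, then $\beta\le\sigma_{i+1}\mathsf h_0\le g_i^{(i)}$. Hence $\beta(i+1,i+1)=0$ almost surely. By induction, $\beta$ vanishes on the diagonal of $[-q,q]^2$, which forces $\beta=\mathsf h_0$ on that square. ∎

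*Proof of Theorem 1.2.* Let $\alpha<1$. By Corollary 3.2 and Lemma 4.2, the entire function $t\mapsto\Xi(g;e^{t\varepsilon})$ solves (2.5) with the correct initial value. So it has the same Taylor series at $0$ as $F_t(g)$.

Each application of $\mathcal A$ enlarges the box by at most one. Hence $|\mathcal A^jF_t(g)|\le C^jj!$ uniformly in $t$, and $F_t(g)$ is real analytic. The two functions therefore agree.

Now shrink the contours in (4.1) to small circles around $0$. At most one variable can take the residue at $\alpha$, and these residues give the odd terms of (1.6). Both sides of (1.6) are real analytic in $\alpha>0$; for the left side, condition on the number of boundary rings. The formula follows for all $\alpha>0$. ∎

## 5. Multi-point distributions

Fix integers $0=X_0<\dots<X_k=p$ and $0=Y_0<\dots<Y_l=q$. Let $(g_{ij})\in\mathcal C$ satisfy $g_{ij}\in\frac12(X_i+Y_j)+\mathbb Z$, with neighboring entries differing by at most half the distance between the grid points.

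Extend $g$ first in $y$ and then in $x$, placing the increments $+\frac12$ before the increments $-\frac12$ in each gap. The result is a height array, and all the new constraints are redundant. We keep only the columns $X_i$.

For an interval $B$ of steps, put
$$\Pi(B;Z)=Z^{\#B/2}\prod_{y\in B}c(b_yZ).$$
Let $\pi_B$ be the product of the $\pi_y$ along a fixed reduced word for the longest permutation of $B$. By Theorem 3.1, it sorts the types in $B$ into weakly decreasing order. If $B=[1,r]$, define $\pi_B^\circ$ in the same way from the longest signed permutation. It also makes all types in $B$ negative.

**Lemma 5.1.** *Let the interval $B$ immediately follow $B'$. Then*
$$\pi_{B'\cup B}\big[\Pi(B';Z')\Pi(B;Z)\big]=\oint\frac{\mathsf E(Z;Z')\,Z^{\#B}W^{-\#B}}{\mathsf E(Z;W)\mathsf E(W;Z')}\,\Pi(B'\cup B;W)\,\mathsf dW\tag{5.1}$$
*for $|z'|<|w|<|z|$. If $B'$ starts at step 1, then*
$$\pi_{B'\cup B}\,\pi^\circ_{B'}\,\Pi(B'\cup B;Z)=\oint\frac{\mathsf L(W)}{\mathsf L(Z)}\,\frac{Z^{\#B'+\#B}W^{-\#B}}{\mathsf E(Z;W)}\,\Pi(B'\cup B;W)\,\mathsf dW\tag{5.2}$$
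*for $\max(1,\alpha)<|w|<|z|$. Either interval may be empty.*

*Proof.* For (5.1), consider a single sequence of steps $\mu\to\dots\to\nu$, indexed by $B'\cup B$, with the additional weight $s_\mu(1/Z')s_\nu(Z)$. Impose $\lambda_1\le0$ between $B'$ and $B$. By (2.1) and (2.2), the generating function is
$$Z'^{-\#B'/2}Z^{-\#B/2}\,\Pi(B';Z')\Pi(B;Z)/\mathsf E(Z;Z').$$
The proof of Theorem 3.1 applies to this single column. It shows that $\pi_{B'\cup B}$ replaces the constraint by $\mu_1\le\#B'/2$ and $\nu_1\le\#B/2$. Evaluating the new sum by (2.2) gives (5.1).

For (5.2), take $p=0$ and the single constraint $\lambda_1(0,0)\le0$. Then $\Phi=\mathsf L(Z)Z^{-q/2}\Pi(B'\cup B;Z)$, with $q=\#B'+\#B$. The operators replace the constraint by $\lambda_1(0,0)\le\#B'$ and $\lambda_1(0,q)\le q/2$. Apply (2.2) again. ∎

Define $D_a$, $s_{aj}$ and $s'_{aj}$ from $(g_{ij})$ as in (1.2), so that $s_{aj}\ge s'_{aj}\ge s_{a,j-1}$. With $W_{k+1}=U_j$ and $Z'_{k+1}=U_{j-1}$, let
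$$\mathsf T_j\phi=\oint\frac{\mathsf L(Z'_1)}{\mathsf L(W_1)}\prod_{a=1}^k\frac{\mathsf E(W_{a+1};Z_a)\mathsf E(W_{a+1};Z'_a)\,W_a^{s_{aj}}Z_a'^{-s'_{aj}}\,\mathsf dW_a\,\mathsf dZ'_a}{\mathsf E(W_{a+1};W_a)\mathsf E(W_a;Z_a)\mathsf E(W_a;Z'_a)\mathsf E(Z'_{a+1};Z'_a)}\,\phi(Z'_1,\dots,Z'_k).$$
All contours in this section are circles, with radii ordered by
$$\max(1,\alpha)<Z_1=Z'_1<W_1<\dots<Z_k=Z'_k<W_k<U_0<\dots<U_l.$$

**Theorem 5.2.** *With $Z_{k+1}=U_l=V$, we have*
$$\Psi_g(V)=\frac{V^{g_{k,-l}}}{\mathsf L(V)c(V)^m}\oint\mathsf L(Z_1)(\mathsf T_l\cdots\mathsf T_11)\prod_{a=1}^k\frac{c(Z_a)^{X_a-X_{a-1}}\,\mathsf dZ_a}{Z_a^{D_a(l)}\mathsf E(Z_{a+1};Z_a)}\prod_{j=1}^l\frac{c(U_{j-1})^{Y_j-Y_{j-1}}\,\mathsf dU_{j-1}}{U_{j-1}^{g_{k,-j}-g_{k,1-j}}\mathsf E(U_j;U_{j-1})}.\tag{5.3}$$

*Proof.* Let $N_{a,j}$ count the steps of type $a$ in the $j$-th gap $(Y_{j-1},Y_j]$. For $1\le a\le k$,
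$$N_{-a,j}=s_{aj}-s'_{aj},\qquad N_{a,j}=s'_{aj}-s_{a,j-1}.$$
Use these relations and $s_{k+1,0}=0$ to define $s_{k+1,j}$ and $s'_{k+1,j}$. Note also that
$$N_{k+1,j}=\tfrac12(Y_j-Y_{j-1})+g_{k,-j}-g_{k,1-j}.\tag{5.4}$$

Start from the chain $g^0$, whose steps of type $a$ form an interval $B_a$ of size $s_{al}$. Its threshold at the $i$-th point of (3.1) is $g_{i,-l}-\frac12\sum_{a>i}s_{al}$. By (2.1) and (2.2),
$$\Phi_{g^0}=V^{g_{k,-l}-s_{k+1,l}}\oint\mathsf L(Z_1)\prod_{a=1}^k\frac{c(Z_a)^{X_a-X_{a-1}}\,\mathsf dZ_a}{Z_a^{D_a(l)}\mathsf E(Z_{a+1};Z_a)}\prod_{a=1}^{k+1}\Pi(B_a;Z_a).$$

We fill the gaps in the order $j=l,\dots,1$. Before the $j$-th gap is filled, $[1,Y_j]$ consists of intervals $B_a$ of type $a$ and size $s_{aj}$. They enter the integrand only through $\prod_a\Pi(B_a;Z_a)$, where $Z_{k+1}=U_j$. We send an interval, called the carrier, to the boundary and back.

1. The carrier starts as the first $N_{-k-1,j}$ steps of $B_{k+1}$.
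2. For $a=k,\dots,1$, sort $B_a$ together with the carrier by (5.1), and call the new variables $W_a$. The carrier moves to the front and absorbs $N_{-a,j}$ steps of type $a$, leaving $s'_{aj}$ of them.
3. Make the types in the carrier negative and sort it with the rest of $B_1$, by (5.2). Call the new variables $Z'_1$. The carrier moves to the back and absorbs $N_{1,j}$ steps of type 1.
4. For $a=2,\dots,k+1$, sort the carrier with the rest of $B_a$ by (5.1), and call the new variables $Z'_a$. The carrier absorbs $N_{a,j}$ steps of type $a$.

The carrier now occupies the $j$-th gap and has the types of $g$. At $b=1$ it contributes $c(U_{j-1})^{Y_j-Y_{j-1}}U_{j-1}^{(Y_j-Y_{j-1})/2}$, where $U_{j-1}=Z'_{k+1}$.

In the product of the kernels, $W_a$ has exponent $N_{-a,j}+s'_{aj}=s_{aj}$, and $Z'_a$ has exponent $-s'_{aj}$. So this product is the kernel of $\mathsf T_j$ multiplied by
$$U_j^{s_{k+1,j}}U_{j-1}^{-s'_{k+1,j}}/\mathsf E(U_j;U_{j-1}).$$
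Collecting the powers of the $U_j$ by (5.4) gives (5.3). ∎

The variables in $\mathsf T_j$ carry no decaying weight. To take a limit, we replace these integrals by finite sums.

**Lemma 5.3.** *Let $\phi$ be a polynomial, symmetric in each $Z'_a$ and of degree at most $s'_{aj}$ in each variable of $Z'_a$. Then $\mathsf T_j\phi$ is a polynomial of degree at most $s_{aj}$ in each variable of $Z_a$. It equals the sum of residues taken in the order of (1.3), with $1/U_{j-1}$ in place of $-U_{j-1}$. For generic arguments all these poles are simple.*

*Proof.* Write $U'=U_{j-1}$.

*The variables $Z'_a$.* Move their contours to infinity, for $a=k,\dots,1$. With respect to $dz'/z'$, the integrand has degree at most $(n-1)+n-2n=-1$, so there is no residue at infinity. If $Z'_{a+1}\subset W_{a+1}\cup U'$, then $\mathsf E(W_{a+1};Z'_a)$ cancels the poles at points of $W_{a+1}$. Only simple poles at points of $W_a\cup U'$ remain.

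*The variables $W_a$.* In each resulting term, shrink their contours to $0$, for $a=1,\dots,k$. Poles at coinciding variables of $W_a$ cancel against $\mathsf dW_a$. The poles of $\mathsf L(Z'_1)$ that involve only $W_1$ cancel against $1/\mathsf L(W_1)$. The poles of $W_a$ at points of $Z_{a-1}$ cancel against $\mathsf E(W_a;Z_{a-1})$. Away from $0$, this leaves simple poles at points of $Z_a\cup1/U'$.

At $w=0$ the order is at least $s_{aj}-(n-1)+2n-n=s_{aj}+1$. If $w$ also belongs to $Z'_a$, the order is at least this number plus $-s'_{aj}-(n-1)+n-1$, which gives $s_{aj}-s'_{aj}+1\geq1$. So there is no residue at $0$.

*Polynomiality.* In the original integral, move one variable $z\in Z_a$ outward across the contour of $W_a$. The integral that remains is holomorphic and bounded at infinity. In the residue at $w=z$, the factor $\mathsf E(W_{a+1};z)$ cancels the poles at $W_{a+1}$, and the residue is $O(z^{s_{aj}})$. Hence $\mathsf T_j\phi$ is a polynomial in $z$ of degree at most $s_{aj}$. ∎

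Since $s_{a,j-1}\le s'_{aj}$, the lemma applies to every factor of $\mathsf T_l\cdots\mathsf T_11$.

**Example 5.4.** Suppose that $g_{ij}=g_{i0}+g_{0j}-g_{00}$, so that all $s_{aj}$ with $a\le k$ vanish. Then $\mathsf T_j1$ does not depend on the $Z_a$. Setting them to zero and using (2.2) gives $\mathsf T_j1=\mathsf L(U_{j-1})/\mathsf L(U_j)$. Hence
$$\Psi_g=V^{-g_{00}}\,\Psi_{g(\cdot,0)}\Psi_{g(0,\cdot)},$$
and the integrand of (4.1) is a product of two Pfaffians.

For $p=q=1$ and $g=-\frac12(|x|+|y|)$, one finds
$$\Psi_g(v_1,v_2)=\Big(\frac{(2+\alpha)v_1v_2+v_1+v_2-\alpha}{v_1v_2(1+v_1)(1+v_2)}\Big)^2.$$
At $\alpha=0$, formula (4.1) evaluates to $1-e^{-t}$. This is the probability that the clock at $1$ has rung, as it should be.

## 6. Scaling limit

Fix $h\in\mathcal C$ and use the scaling (1.1). Choose symmetric thresholds $g_{ij}$ of the correct parity within distance $1$ of $Mh_{ij}+5ij$. For large $M$ they satisfy the assumptions of Section 5.

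We replace each multiplicative variable by $e^{-z/M}$ and write $\Psi^M(V)$ for $\Psi_g$ in the new variables. Then $\alpha=e^{\rho_M/M}$ with $\rho_M\to\rho$, and $c(z)$ becomes $\cosh(z/2M)$. Imaginary parts and distances are taken modulo $2\pi M$, and $\|\cdot\|$ is the largest modulus of a variable. The constants $C,c>0$ do not depend on $n$ or $M$.

The factors of $\mathsf E$, $\mathsf L$ and $\mathsf dZ$ are of the form $[z]/M$, where $[z]=M(1-e^{-z/M})$. All powers of $M$ cancel, both in (5.3) and in the residues of Lemma 5.3. For $\operatorname{Re}z=O(M)$ and $|\operatorname{Im}z|\le\pi M$, the quantity $|[z]|$ is comparable to $|z|$, and
$$|\cosh(z/2M)|^{M^2}\le\exp\big(C(\operatorname{Re}z)^2-c(\operatorname{Im}z)^2\big).\tag{6.1}$$

### 6.1. Bounds for the symbol

**Lemma 6.1.** *For fixed even $n$, the functions $\Psi^M$ converge locally uniformly on $\mathbb C^n$ to an entire extension of $\psi_h$. For fixed $K$, even $2\le n\le M^2$ and $|\operatorname{Re}v_i|\le K\sqrt n$,*
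$$|c(V)^m\Psi^M(V)|\le(n+\|V\|)^{Cn^2}.$$

*Proof.* We use the following consequence of the subharmonicity of $\log|\phi|$. Let $d$ be the minimum of $1$ and of $O(n^2)$ quantities of the form $|z\pm z'|$, $|z\pm\rho_M|$ or $|\operatorname{Im}(z\pm z')|$, none identically zero. On a polydisc of radius $r\le1$, the mean of $\log(1/d)$ is $O(\log(n/r))$. Therefore:

$(*)$ *If $\phi$ is holomorphic on the polydisc and $|\phi|\le Bd^{-Cn^2}$, then $|\phi|\le B(n/r)^{C'n^2}$ at its center.*

*The residue sums.* Let $\phi_j=\mathsf T_j\cdots\mathsf T_11$. By Lemma 5.3, $\phi_j$ is a sum of at most $C^n$ terms. Each is the product of a value of $\phi_{j-1}$, a ratio of $O(n^2)$ brackets, and an exponential. The exponential is at most $e^{Cn^{3/2}}$ when all real parts are $O(\sqrt n)$.

The function $\phi_j$ is entire in the $Z_a$. Its defining integral shows that it has no poles where two $U$-variables coincide. So its poles lie on the hyperplanes $u=-u'$ and $u=\pm\rho_M$. Let $d_0$ be the minimum of $1$ and the distance to these. Induction on $j$, using $(*)$ with $r=d_0/10$, gives
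$$|\phi_j|\le\big((n+\|\cdot\|)/d_0\big)^{Cn^2}.\tag{6.2}$$

For fixed $n$ and generic arguments, the residues converge term by term to those of (1.3). By (6.2), Vitali's theorem and induction, $\phi_j\to T_j\cdots T_11$ locally uniformly off the polar hyperplanes. In particular, the limit is entire in the $Z_a$. For $V$ as in (1.4), the bounds (6.1) and (6.2) allow dominated convergence, so $\Psi^M(V)\to\psi_h(V)$.

*Continuation in $V$.* Place $Z_1,\dots,Z_k,U_0,\dots,U_{l-1},V$ on the lines with real parts $-|\rho|-1,\dots,-R$, where $R=|\rho|+k+l+1$. Given a generic target $V$, let $d$ be the minimum of $1$, the $|\operatorname{Im}(v_i+v_j)|$, and the $|\operatorname{Im}(v_i-v_j)|$ with $i\ne j$. Choose an odd periodic function $\vartheta$ such that
$$\vartheta(\operatorname{Im}v_i)=\operatorname{Re}v_i+R,\qquad|\vartheta|\le C\sqrt n,\qquad\operatorname{Lip}\vartheta\le C\sqrt n/d.$$

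Move all variables by $z\mapsto z+\theta\vartheta(\operatorname{Im}z)$, for $0\le\theta\le1$. These maps are bi-Lipschitz, commute with $z\mapsto-z$, and fix the real axis. So no pole is crossed, and the final contours stay at distance at least $cd/\sqrt n$ from all poles. By (6.1) and (6.2), the continued integral is at most $((n+\|V\|)/d)^{Cn^2}$.

The function $c(V)^m\Psi^M$ is entire by Corollary 3.4, so $(*)$ removes $d$. Vitali's theorem now gives convergence on all of $\mathbb C^n$. ∎

Put $\delta_0=|\rho|+1$ and $\operatorname{sh}z=2\sinh(z/2M)$. For even $n$, define
$$J(V)=\Psi^M(V)\,c(V)^{m+M^2}\prod_{i<j}\frac{\operatorname{sh}(v_i-v_j)}{\operatorname{sh}(v_i+v_j+4\delta_0)}.$$

**Lemma 6.2.** *For all even $n\ge2$ and $-\delta_0\le\operatorname{Re}v_i\le\delta$, we have $|J(V)|\le e^{Cn^{3/2}\log n}$.*

*Proof.* The function $J$ is holomorphic for $\operatorname{Re}v_i\ge-\delta_0$, and its modulus is periodic. By the three lines theorem,
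$$\Lambda(w)=\log\sup\{|J(V)|:\operatorname{Re}v_i=w_i-\delta_0\}$$
is convex on $[0,\infty)^n$.

At $w=0$ we have $|\operatorname{sh}(v_i+v_j+4\delta_0)|=|\operatorname{sh}(v_i+v_j)|$, so the product in $J$ has modulus $|\mathsf S(V)|$. Here the sum defining $\Phi_g$ converges and has nonnegative coefficients. Let $R_0=e^{\delta_0/M}$. Bound each alternant by its $n!$ terms, and drop all constraints on the walks except those on the starting points of each pair. This gives
$$|c(V)^m\Theta_g|\le n!\,\cosh(\delta_0/2M)^{nm}\Big(\sum_{\ell'<\ell\le g_{00}}\alpha^{\ell-\ell'-1}R_0^{\ell+\ell'}\Big)^{n/2}\le n!\,(CM)^n.$$
In (3.2), the inverse of each last factor has modulus at most $C(1+|v_i|)/M$. Together with (6.1), this yields $\Lambda(0)\le Cn\log n$.

Let $w\in[0,\delta+\delta_0]^n$. If $n\le M^2$, Lemma 6.1 and (6.1) give $\Lambda(\sqrt n\,w)\le Cn^2\log n$. By convexity, $\Lambda(w)\le Cn^{3/2}\log n$.

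If $n>M^2$, Corollary 3.4 shows that $\Lambda(w)-CM\sum w_i$ is bounded above on $[0,\infty)^n$. Being convex, it is at most $\Lambda(0)$. Hence $\Lambda(w)\le Cn\log n+CMn\le Cn^{3/2}$. ∎

### 6.2. Convergence of the series

**Lemma 6.3.** *The probability $\mathsf P(\mathsf h_{16M^3}\le g-4M^3)$ converges to the right side of (1.5). The integral of the absolute value of the $n$-th integrand in (1.5) is $O(e^{-cn^{5/3}})$.*

*Proof.* In (1.6), take $v_i=\delta+\mathbf i\theta_i$ with $|\theta_i|\le\pi M$. The shift of $g$ and the time evolution contribute, for each variable,
$$f_M(v)=\exp\big(4M^2v-8M^3\tanh(v/2M)\big)\longrightarrow e^{v^3/3}.$$
The other one-variable factors are bounded and converge to those of (1.5). With Lemma 6.1, the integrands converge pointwise. It remains to dominate them.

Put $u=\cosh^2(\delta/2M)/|c(v)|^2\ge1$. Then $\operatorname{Re}\tanh(v/2M)=u\tanh(\delta/2M)$. By the choice of $\delta$, for large $M$,
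$$|f_M(v)\,c(v)^{-m-M^2}|\le Ce^{-11M^2(u-1)}\le Ce^{-\theta^2}.$$
By Lemma 6.2, for $n\ge2$ of either parity, the integrand is at most
$$e^{Cn^{3/2}\log n-\sum\theta_i^2}\,Q,\qquad Q=\prod_{i<j}\frac{|\operatorname{sh}(v_i-v_j)\operatorname{sh}(v_i+v_j+4\delta_0)|}{|\operatorname{sh}(v_i+v_j)|^2}.$$

For $a>0$ we have the Fourier series
$$\varphi_a(\theta):=\log|\operatorname{sh}(a+\mathbf i\theta)|=\frac a{2M}-\sum_{r\ge1}\frac{e^{-ra/M}}r\cos\frac{r\theta}M.$$
Take $a=2\delta-4\delta_0\ge2$. For $0<z<1$ we have $0\le2z^{2\delta}-z^{2\delta+4\delta_0}\le z^a$. Also $\operatorname{Re}P^2\le|P|^2$ for $P=\sum_je^{\mathbf ir\theta_j/M}$. These two inequalities give
$$\sum_{i,j}(\varphi_{2\delta+4\delta_0}-2\varphi_{2\delta})(\theta_i+\theta_j)\le-\sum_{i,j}\varphi_a(\theta_i-\theta_j).$$
Removing the diagonal terms,
$$Q\le C^n\prod_i(1+|\theta_i|)\prod_{i<j}\frac{|\operatorname{sh}(\mathbf i\theta_i-\mathbf i\theta_j)|}{|\operatorname{sh}(a+\mathbf i\theta_i-\mathbf i\theta_j)|}.$$
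Each ratio is at most $1$, and it is at most $\frac12$ if $|\theta_i-\theta_j|\le1$.

Either $\sum\theta_i^2\ge\frac12n^{5/3}$, or at least $n/2$ of the $\theta_i$ lie in $[-n^{1/3},n^{1/3}]$. In the second case at least $cn^{5/3}-n$ pairs are within distance $1$. In both cases the integrand is at most
$$\exp\Big(Cn^{3/2}\log n-cn^{5/3}-\tfrac14\sum\theta_i^2\Big).$$
Since $\frac53>\frac32$, dominated convergence applies to the whole series. ∎

### 6.3. Recovering the law

**Lemma 6.4.** *A probability measure on $\mathcal C$ is determined by the values of its distribution function on $\mathcal C$.*

*Proof.* Write a point of $\mathcal C$ as $(H^0,\dots,H^l)$, where $H^j=(H_{ij})_i$. The entries $H^0_i=H^0_{-i}$ are free, and the only other conditions are that each $H^j-H^{j-1}$ is weakly increasing in $i$. Let $\mu$ be the difference of two measures whose distribution functions agree on $\mathcal C$. We prove the following by induction on $j$.

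$(P_j)$ *If $h^{j+1}-h^j,\dots,h^l-h^{l-1}$ are strictly increasing, then the signed measure*
$$\mu\big((H^0,\dots,H^{j-1})\in\cdot\,,\ H^j\le h^j,\dots,H^l\le h^l\big)$$
*vanishes on the set where $h^j-H^{j-1}$ is strictly increasing.*

Conditions involving the index $-1$ or $l+1$ are omitted. Thus $(P_0)$ holds by hypothesis, and $(P_{l+1})$ says that $\mu=0$.

Assume $(P_j)$ and fix $h^{j+1},\dots,h^l$. Restrict $\mu$ to the corresponding event and disintegrate over $H^0,\dots,H^{j-1}$. Let $F$ be the distribution function of the conditional signed measure of $H^j$. For almost every conditioning, $F(z)=0$ for all rational $z$ such that $z-H^{j-1}$ and $h^{j+1}-z$ are strictly increasing. By right continuity, the first condition can be relaxed to weakly increasing.

For arbitrary $z$, let $\underline z\le z$ be the largest vector with $\underline z-H^{j-1}$ weakly increasing; for $j=0$, let $\underline z=z$. Then $F(z)=F(\underline z)$, and $z\mapsto\underline z$ is continuous. So $F$, and with it the conditional measure, vanishes on the open set where $h^{j+1}-\underline z$ is strictly increasing. Since $\underline z=z$ on the support, this proves $(P_{j+1})$. ∎

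*Proof of Theorem 1.1.* The entries $\mathcal H^M_{ij}$ with $i,j\ge0$ converge jointly by Theorem 2.2.

For the other entries, consider the event $\mathsf h_t(p,-q)\le H$. It equals $\{\mathsf h_t\le g\}$, where $g=\mathsf h_0+H+m/2$ on the box. For growth diagrams this is the single constraint $\lambda_1(p,-q)\le H$, so $\Psi_g$ depends only on $H$ and $p+q$. By Theorem 1.2, $\mathsf h_t(p,-q)$ has the law of $\mathsf h_t(0,p+q)$, a shift invariance in the spirit of [He22]. Hence $\mathcal H^M$ is tight.

Let $\mathcal H$ be a subsequential limit, and let $F(h)$ be the right side of (1.5). Lemma 6.3 gives
$$\mathsf P(\mathcal H_{ij}<h_{ij}\text{ for all }i,j)\le F(h)\le\mathsf P(\mathcal H\le h).$$
Adding a constant $s$ to all $h_{ij}$ multiplies $\psi_h(V)$ by $e^{-s\Sigma V}$. So $F(h+s)$ is continuous in $s$, and $F(h)=\mathsf P(\mathcal H\le h)$. By Lemma 6.4, all subsequential limits have the same law, and (1.5) determines it. ∎

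## 7. Concluding remarks

Theorem 3.1 is the recursion satisfied by K-theoretic Schubert classes of the isotropic flag varieties [KN17], with one extra parameter at the boundary. In this sense, Theorem 1.2 extends the correspondence of [IMS23] from Grassmannians to flags of type BC.

We have not treated $\rho=-\infty$, where the estimate of $\Lambda(0)$ would have to use the nonintersection of paired walks. We have also not treated joint laws at several times. Finally, it would be interesting to know on which faces of $\mathcal C$, beyond the one in Example 5.4, the series (1.5) reduces to a Fredholm Pfaffian.
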